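\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}

\newcommand\Ex{\mathop{\mathbb E}\nolimits}
\newcommand\mass{\mathop{\rm mass}\nolimits}
\newcommand\eps{\varepsilon}

\title{MDS tree codes and the size of the field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a triangular totally nonsingular matrix of order $n$ exists
only over fields with at least $2^{n^{1/2-o(1)}}$ elements. We derive the
same bound for MDS linear tree codes and for two-point Birkhoff
interpolation in prime fields.
\end{abstract}

\section{Introduction}

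Schulman introduced tree codes in order to protect interactive protocols
against noise~\cite{schulman}. In search of an explicit construction,
Pudl\'ak~\cite{pudlak} studied the linear tree codes of rate $1/2$ that
attain the Singleton bound, the \emph{MDS tree codes}. He proved that they
correspond to \emph{triangular totally nonsingular matrices}, the lower
triangular matrices in which a minor vanishes only if the triangular shape
forces it to. He conjectured that such matrices exist over fields of
polynomial size and asked whether at least subexponential size is enough.
Explicit asymptotically good tree codes have recently been found by other
means~\cite{dittmer-ostrovsky,wang}, and a weaker property of matrices can
be achieved over fields of quadratic size~\cite{pudlak22}. These results do
not tell us how large the field of an MDS tree code has to be.

For matrices of order $n$, fields with more than $4^n$ elements suffice,
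even if the matrix is required to be Toeplitz~\cite{hst}. The published
lower bounds that we know of are polynomial. A linear bound is easy, and
Ardila proved one for the closely related Catalan matroid~\cite{ardila}.
For convolutional codes with a maximum distance profile, which lead to
block triangular matrices with a fixed number of large blocks, there are
superlinear bounds of Chen~\cite{chen} and of Shi, Qiu and Fang~\cite{sqf}.
We prove the following theorem, which shows in particular that Pudl\'ak's
conjecture is false. All logarithms are binary.

\begin{theorem}\label{main}
There is a constant $C$ such that if a triangular totally nonsingular
matrix of order $n$ exists over a field with $q$ elements, then
\[
\log q\ \geq\ \sqrt n\cdot 2^{-C\sqrt{\log n}}.
\]
\end{theorem}

Nothing is assumed about the characteristic or about the structure of the
matrix. The bound falls short of $2^{\Omega(n)}$, so the question about
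subexponential fields remains open.

The proof counts the vectors that can be obtained from one column of the
matrix by Gaussian elimination within the first $N$ rows and columns. We
look only at $L$ later coordinates of these vectors, where $L$ is a little
larger than $\log q$. We show that multiplying $N$ by $2K$, for a suitable
large $K$, multiplies the logarithm of the number of these vectors by
$\Omega(K)$. Since there are only $q^L$ vectors, the order of the matrix
cannot be much larger than $L\log q$. The main new ingredient is an exchange
argument. It shows that if random points are always in general position, and
their number is large compared with the entropy of each, then projecting one
of them from another loses almost no entropy.

The paper is organized as follows. In Section~\ref{s-basic} we define the
vectors that we count. In Section~\ref{s-boxes} we show that a set of vectors
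either has a widely branching tree or can be covered by few small boxes. In
Section~\ref{s-poly} we use polynomials to get many vectors from a tree.
Section~\ref{s-arcs} contains the exchange argument. In Section~\ref{s-proof}
we use it to exclude the boxes and finish the proof. The last section gives
the consequences for tree codes and interpolation.

\section{Basic concepts and facts}\label{s-basic}

We assume familiarity with the chain rule for mutual information, the data
processing inequality and Pinsker's inequality (see~\cite{cover-thomas}).
Throughout, $F$ is a field with $q$ elements and $\ell=\log q$. Intervals are
intervals of integers. We write $T[I|J]$ for the submatrix of $T$ with rows
$I$ and columns $J$, with a dot in place of $I$ if all rows are taken. The
$j$th column of $T$ is $t_j$, and $v_I$ is the restriction of $v$ to~$I$.

\begin{definition}
A \emph{pattern} is a pair $(I,J)$ of sets $I=\{i_1<\dots<i_s\}$ and
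$J=\{j_1<\dots<j_s\}$, $s\geq 0$, such that $j_1\leq i_1,\dots,j_s\leq i_s$.
It \emph{lies in} $U$ if $I\cup J\subseteq U$. A lower triangular matrix $T$
is \emph{triangular totally nonsingular} (TTN) if $T[I|J]$ is nonsingular
for every pattern $(I,J)$.
\end{definition}

Equivalently, $(I,J)$ is a pattern if some bijection $J\to I$ decreases no
element. Hence the union of two patterns with disjoint rows and disjoint
columns is a pattern. Principal submatrices of TTN matrices are TTN.

Let $T$ be TTN and let $P=(I,J)$ be a pattern. Put
\[
E_Pv=v-T[\,\cdot\,|J]\,T[I|J]^{-1}v_I,\qquad T_P=E_PT.
\]
Thus $E_Pv$ is the unique vector that vanishes on $I$ and differs from $v$
by a combination of the columns $t_j$, $j\in J$. If $P=(S,S)$, we write $E_S$
and $T_S$.

\begin{fact}\label{f}
Let $T$ be TTN and let $P$ be a pattern.
\begin{enumerate}
\item[(a)] If $(I',J')$ is a pattern that shares no row and no column with
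$P$, then $T_P[I'|J']$ is nonsingular and
\[
E_{P\cup(I',J')}v=E_Pv-T_P[\,\cdot\,|J']\,T_P[I'|J']^{-1}(E_Pv)_{I'}.
\]
\item[(b)] If all indices of $P$ precede all indices of a pattern $Q$, then
$E_{P\cup Q}=E_QE_P$.
\item[(c)] If $P$ lies in an interval $U$, then $E_Pt_j=t_j$ for $j$ after
$U$, and deleting the rows and columns with indices in $U$ from $T_P$ leaves
a TTN matrix.
\item[(d)] If $j$ precedes all elements of $S$, then
$E_St_j=t_j+\sum_{i\in S}\xi_it_i$ with all $\xi_i\neq0$.
\end{enumerate}
\end{fact}

\begin{proof}
In (a), $T_P[I'|J']$ is a Schur complement in the nonsingular submatrix given
by $P\cup(I',J')$. The formulas in (a) and (b) follow from the uniqueness
above; in (b) we use that the columns of $Q$ vanish on the rows of $P$. In
(c), the rows before $U$ and the columns after $U$ are the same in $T_P$ as
in $T$. So the remaining matrix is lower triangular, and it is TTN by (a).
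Part (d) is Cramer's rule, since $(S,S\cup\{j\}\setminus\{i\})$ is a pattern.
\end{proof}

The vectors that we will count are the elements of the sets
\[
X(m)=\{E_Pt_j\ :\ j\leq m,\ P\text{ is a pattern that lies in }[1,m]\}.
\]
Fix an integer $L\geq100$ divisible by $4$; its value will be chosen in
Section~\ref{s-proof}.

\begin{definition}
We say that $N$ \emph{yields} $h$ if, for every TTN matrix of order $N+L$
over $F$, the restriction of $X(N)$ to the last $L$ coordinates contains at
least $2^{hL}$ nonzero vectors.
\end{definition}

There are fewer than $2^{\ell L}$ nonzero vectors in $F^L$. So if $N$ yields
some $h\geq\ell$, then there is no TTN matrix of order $N+L$.

\begin{lemma}\label{l-base}
For every integer $h\geq1$, the number $N=16^hL$ yields $h$.
\end{lemma}

\begin{proof}
Consider the vectors $E_St_1$ with $S\subseteq[2,N]$ and $|S|=L/4$. By
Fact~\ref{f}(d), the difference of two of them is a nontrivial combination of
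at most $L/2$ of the first $N$ columns. Such a combination does not vanish on
the last $L$ rows, and neither do the vectors themselves. Their number is
$\binom{N-1}{L/4}\geq(16^h)^{L/4}=2^{hL}$.
\end{proof}

\begin{lemma}\label{l-stack}
Suppose that $N$ yields $h$. Let $T$ be TTN and let $W$ be a set of $L$ of
its indices, all larger than $KN$. Then there are at least $2^{KhL}$ distinct
matrices of the form $T_P[W|j_1,\dots,j_K]$, where $P$ lies in $[1,KN]$ and
$j_1<\dots<j_K\leq KN$ are not columns of $P$.
\end{lemma}

\begin{proof}
Let $U_s=((s-1)N,sN]$. For $s=K,K-1,\dots,1$ we choose a pattern $P_s$ and an
index $j_s$ in $U_s$, and we let $P$ be the union of these patterns. Let
$Q=P_{s+1}\cup\dots\cup P_K$. By Fact~\ref{f}(b) and (c),
$E_Pt_{j_s}=E_QE_{P_s}t_{j_s}$, so the $s$th column does not depend on the
choices still to be made. The principal submatrix of $T_Q$ on $U_s\cup W$ is
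TTN, and the vector $E_{P_s}t_{j_s}$ computed in this submatrix agrees on $W$
with $E_QE_{P_s}t_{j_s}$. Hence we can give the $s$th column at least
$2^{hL}$ nonzero values. If it is nonzero, then $j_s$ is not a column of $P$.
\end{proof}

\section{Trees and boxes}\label{s-boxes}

A \emph{$k$-tree} is a nonempty set of words in $F^k$ in which every proper
prefix of a word has exactly $2^k$ extensions by one symbol. A set of vectors
\emph{has} a $k$-tree if its restriction to some $k$ coordinates, taken in a
suitable order, contains one. A \emph{box of side} $B$ is a Cartesian product
of subsets of $F$ of size at most $B$. The proof of the next lemma uses a
variant of Littlestone's dimension~\cite{littlestone}.

\begin{lemma}\label{l-box}
Let $2L\leq q$ and $2^k\geq4L^2$. If $Y\subseteq F^W$, $|W|\leq L$, has no
$k$-tree, then $Y$ can be covered by at most $2^{4k\ell}$ boxes of side
$2^{2k}$.
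\end{lemma}

\begin{proof}
Put $b=2^k$ and $B=b^2$. We define the \emph{depth} of nonempty sets. Every
such set has depth at least $0$. A set $Z$ has depth at least $t+1$ if, for
some coordinate $i$, at least $B$ of the fibers $\{z\in Z:z_i=\alpha\}$ have
depth at least $t$.

Let $Z$ have depth exactly $t$. For every $i$, fewer than $B$ values $\alpha$
give a fiber of depth at least $t$. These values define a box, and every
element of $Z$ outside it belongs to one of at most $Lq$ fibers of smaller
depth. By induction, $Z$ is covered by $(2Lq)^t\leq2^{2t\ell}$ boxes of side
$B$. Thus it suffices to find a $k$-tree when $Y$ has depth at least $2k$.

In that case the definition gives a decision tree with $2k$ levels in which
every inner node asks about one coordinate and has $B$ children, and every
leaf is consistent with an element of $Y$. No coordinate is repeated along a
path. At least $(B/L)^{2k}\geq2^{2k}B^kb^k$ paths ask about the same sequence
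of coordinates, and we keep only these paths.

Call a node \emph{big} if it has at least $b$ remaining children. Go through
the levels from the bottom to the top. At each level keep either the big
nodes or the others, whichever carry more leaves. At the end at least
$B^kb^k$ leaves remain, and in each level either all nodes are big or none
is. At least $k$ levels are big, since $B^jb^{2k-j}<B^kb^k$ for $j<k$. Keep
$b$ children of every node in $k$ big levels and one child of every other
node. On the coordinates of these $k$ levels we get a $k$-tree.
\end{proof}

\section{From a tree to many vectors}\label{s-poly}

We now show that a $k$-tree can be turned into $\Omega(k)$ bits on each of
$L$ later coordinates, at the cost of $kL$ additional indices. The last part
of the proof adapts the argument with a polynomial of minimal degree from the
solution of the joints problem~\cite{guth-katz,kss,quilodran}; for positive
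characteristic see~\cite{carbery-iliopoulou}.

\begin{proposition}\label{p-poly}
Let $2^k\geq4L^2$, $m\leq m'$ and $N\geq m'+kL$. Let $T$ be a TTN matrix of
order $N+L$ such that the restriction of $X(m)$ to $(m,m']$ has a $k$-tree.
Then the restriction of $X(N)$ to $W=(N,N+L]$ contains at least $2^{kL/20}$
nonzero vectors.
\end{proposition}

\begin{proof}
Let $J\subseteq(m,m']$ be the coordinates of the tree. For every word $f$ of
the tree choose $v_f\in X(m)$ whose restriction to $J$ is $f$. Split
$(m',m'+kL]$ into consecutive intervals $U_1,\dots,U_k$ of length $L$. Let
$d_i=\min U_i$ and $D=\{d_1,\dots,d_k\}$. Choose $S_i\subseteq
U_i\setminus\{d_i\}$ uniformly and independently, and let $S=\bigcup_iS_i$.
Define
\[
y(S,f)=\bigl((E_S-E_{S\cup D})(v_f-E_Jv_f)\bigr)_W,
\]
and let $Y$ be the set of all these vectors. By Fact~\ref{f}(b), each of them
is a signed sum of the restrictions of four elements of $X(N)$, with fixed
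signs. Therefore it is enough to prove that $|Y|\geq2^{kL/4}$.

By Fact~\ref{f}(a),
\[
y(S,f)=T_S[W|D]\;T_S[D|D]^{-1}\;T_S[D|J]\;T[J|J]^{-1}f,
\]
and the three square factors are nonsingular. So $f\mapsto y(S,f)$ extends to
a linear map of $F^k$ onto the column space $A_S$ of $T_S[W|D]$.

We claim that for every subspace $V\subseteq F^W$ with $\dim V<L/2$,
\begin{equation}\label{e-evasive}
\Pr[A_S\subseteq V]\leq2^{-kL/2}.
\end{equation}
Fix $S'=S_{i+1}\cup\dots\cup S_k$ and write $E_{S_i}t_{d_i}=\sum_{j\in
U_i}\xi_jt_j$. The $i$th column of $T_S[W|D]$ is $T_{S'}[W|U_i]\,\xi$, and
$T_{S'}[W|U_i]$ is nonsingular. So this column lies in $V$ if and only if
$\xi$ lies in a certain subspace $V'$ of the same dimension. The vector $\xi$
determines $S_i$ by Fact~\ref{f}(d). As $T$ is triangular, each coordinate of
$\xi$ has at most two possible values when the preceding ones are given. In
$V'$, all but $\dim V$ coordinates are determined by the preceding ones.
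Hence at most $2^{\dim V}$ of the $2^{L-1}$ sets $S_i$ put the column in $V$,
which is a fraction of at most $2^{-L/2}$. Using this for $i=k,\dots,1$ we
get~\eqref{e-evasive}.

Suppose that $|Y|<2^{kL/4}$, and give the pairs $(S,f)$ the uniform
distribution. We delete pairs by the following two rules as long as possible.
If, for some $S$, less than a third of the words $f$ remain, delete all pairs
with this $S$. If the remaining pairs with some value $y$ have probability
less than $1/(3|Y|)$, delete them. The deleted pairs have total probability
at most $2/3$, so the set $Y'$ of the remaining values is nonempty.

For $y\in Y'$, let $V_y$ be the sum of the spaces $A_S$ over the remaining
pairs with value $y$. Since $1/(3|Y|)>2^{-kL/2}$, inequality~\eqref{e-evasive}
gives $\dim V_y\geq L/2$. Extend the scalars to the algebraic closure $\bar
F$. As $\bar F$ is infinite, there is a linear map $\pi:\bar F^W\to\bar
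F^{L/2}$ that is surjective on every $V_y$.

Let $\Psi$ be a nonzero polynomial of minimal degree that vanishes on
$\pi(Y')$. There are more than $|Y|$ monomials with all exponents at most
$2^{k/2}$, so $\deg\Psi\leq(L/2)2^{k/2}\leq2^k/4$. A nonzero polynomial of
degree $\Delta$ vanishes on a fraction of at most $\Delta/2^k$ of a $k$-tree.
(Apply induction to its leading coefficient in the last variable, as in the
Schwartz--Zippel lemma.) For every remaining $S$, the polynomial
$f\mapsto\Psi(\pi y(S,f))$ vanishes on a third of the tree. So it is zero,
and $\Psi$ vanishes on the whole space $\pi(A_S)$.

It follows that for $y\in Y'$ the gradient of $\Psi$ at $\pi(y)$ is
orthogonal to $\pi(V_y)=\bar F^{L/2}$. Thus all partial derivatives of $\Psi$
vanish on $\pi(Y')$, and by minimality they are zero polynomials. Then the
nonconstant polynomial $\Psi$ is a $p$th power, where $p$ is the
characteristic. This contradicts the minimality of its degree.
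\end{proof}

\section{Projections of random arcs}\label{s-arcs}

A \emph{random arc} is a family of random vectors $x_i\in F^u$ such that, in
every outcome, any $u$ of them are linearly independent. The vectors need not
be independent as random variables. Let $I\subseteq R$ be sets of indices,
$|I|\leq u-2$, and let $i\notin R$. The vector $x_i$ defines a point of the
projective space of $F^u/\langle x_I\rangle$. We denote by $\mass(i|I,R)$ the
probability of this point in the conditional distribution of $x_i$ given
$x_R$. It is a random variable, which depends on $x_R$ and $x_i$.

The next proposition says that a point of small mass, projected from another
such point, usually still has small mass. The size of the field plays no role
in it.

\begin{proposition}\label{p-arc}
Let $x_c$ and $x_i$, $i\in W$, where $c\notin W$, form a random arc in $F^u$
in which every vector takes at most $2^G$ values, $G\geq1$. Let $\theta>0$,
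$0<\eps<1$ and $1\leq r\leq u-3$, and assume that
\[
G/r\leq\eps^{16},\qquad2^{-G}\leq\eps^{16},\qquad w_0\geq2u,\qquad|W|\geq
w_0+2u.
\]
Independently of the arc, choose uniformly an integer $w\in[w_0,w_0+u)$, a
set $R\subseteq W$ of size $w$, a set $I\subseteq R$ of size $r$ and an index
$a\in W\setminus R$. Then the probability that
\[
\mass(a|I,R)\leq\theta,\quad\mass(c|I,R)\leq\theta\quad\text{and}\quad
\mass(c\,|\,I\cup\{a\},R\cup\{a\})>8\theta/\eps^2
\]
is $O(\eps)$, with an absolute constant.
\end{proposition}

The idea is as follows. If the mass grows, then lines through two of the
points contain many possible values of a third one. Such a value could
replace many different vectors of the arc. But then it can lie only in those
spans that use all of these vectors, and such spans are rare.

We first fix the notation for the proof. Let $\Phi=(R,I,x_R)$. Let $\mu_i$
and $\mu_{ij}$ be the distributions of $x_i$ and of $(x_i,x_j)$ given $\Phi$,
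and let $\tau_{ij}$ be the total variation distance between $\mu_{ij}$ and
$\mu_i\times\mu_j$. Extend $a$ to a uniformly random triple $a,a',b$ of
distinct elements of $W\setminus R$. Then
\begin{equation}\label{e-tau}
\Ex\tau_{ac}\leq\eps^8,\qquad
\Ex\tau_{aa'}=\Ex\tau_{ab}=\Ex\tau_{a'b}\leq\eps^8.
\end{equation}
This is the known fact that conditioning removes correlations (see,
e.g.,~\cite{raghavendra-tan}). Indeed, let $R$ consist of the first $w$
elements of a random ordering of $W$ and let $a$ be the next one. By the
chain rule, the mutual informations of $x_a$ and $x_c$ given $x_R$, summed
over all $w$, are at most $G$. So their average is at most
$G/u\leq\eps^{16}$, and Pinsker's and Jensen's inequalities give the first
bound. For the second, fix $a'$, remove it from $W$ and use it in place
of~$c$.

From now on, points and lines are those of the projective space of
$F^u/\langle x_I\rangle$. Call a value of $x_i$ \emph{light} if its point has
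$\mu_i$-probability at most $\theta$. For a set of points $Z$, let
$\lambda_i(Z)$ be the $\mu_i$-probability that $x_i$ is light and its point
is in $Z$. For a line $\Lambda$, put $f_i(\Lambda)=\lambda_i(\Lambda)$ if
this number is at least $4\theta$, and $f_i(\Lambda)=0$ otherwise. Two
independent samples from $\mu_i$ give distinct points of $\Lambda$ with
probability at least $\frac34f_i(\Lambda)^2$. These events are disjoint for
distinct lines, hence
\begin{equation}\label{e-norm}
\sum_\Lambda f_i(\Lambda)^2\leq2.
\end{equation}

\begin{lemma}\label{l-exchange}
Let $g=\min(f_a,f_{a'},f_b)$. Then $\Ex\sum_\Lambda g(\Lambda)^2\leq80\eps^8$.
\end{lemma}

\begin{proof}
Put $R'=R\cup\{a,a'\}$, $I'=I\cup\{a,a'\}$ and $V=\langle x_{I'}\rangle$. For
$z\in I'$, take the distribution of $x_b$ given $x_{R'\setminus\{z\}}$,
restrict it to the set $V$ and normalize it. Call the result $\nu_z$; if the
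restriction is zero, let $\nu_z=0$. We will estimate in two ways the
expectation of
\[
\Theta=\sum_y\min(\nu_a(y),\nu_{a'}(y)).
\]

\emph{The upper bound.} Fix $R'$, $b$ and $x_{R'}$. Then $I'$ is a uniformly
random subset of $R'$ of size $r+2\leq|R'|/2$, and $(a,a')$ is a uniformly
random pair of distinct elements of $I'$. For a value $y$ of $x_b$, let
$Z(y)$ be the set of those $z\in R'$ for which $x_b=y$ has positive
probability given $x_{R'\setminus\{z\}}$. This set does not depend on $I'$.

If $y\in V$, then $Z(y)\subseteq I'$. Otherwise there would be an outcome in
which the $r+3\leq u$ vectors $x_{I'},x_b$ are linearly dependent. Therefore
$y\in V$ has probability at most $2^{-|Z(y)|}$. There are at most $2^G$
values, so with probability at least $1-2^{-G}$ all values $y\in V$ satisfy
$|Z(y)|\leq2G$. Since $\nu_z(y)>0$ implies $y\in V$ and $z\in Z(y)$, in this
case
\[
\sum_{z,z'\in I'}\sum_y\min(\nu_z(y),\nu_{z'}(y))\leq
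\sum_{z\in I'}\sum_y\nu_z(y)\,|Z(y)|\leq2G(r+2).
\]
Averaging over $(a,a')$ and using $\Theta\leq1$ in the other case, we get
\begin{equation}\label{e-upper}
\Ex\Theta\leq\frac{2G}{r+1}+2^{-G}\leq3\eps^{16}.
\end{equation}

\emph{The lower bound.} Now fix $\Phi,a,a',b$. Consider the triples
$(x,x',y)$ of light values of $x_a,x_{a'},x_b$ that define three distinct
points of a line $\Lambda$ with $g(\Lambda)>0$. Give such a triple the weight
\[
\rho(x,x',y)=g(\Lambda)^2\cdot\frac{\mu_a(x)}{f_a(\Lambda)}\cdot
\frac{\mu_{a'}(x')}{f_{a'}(\Lambda)}\cdot\frac{\mu_b(y)}{f_b(\Lambda)}.
\]
For a fixed line, each fraction is a probability distribution in which no
point has probability more than $1/4$. So the total weight is at least
$\frac14\sum_\Lambda g(\Lambda)^2$. Any two members of a triple determine
$\Lambda$. It follows that the triples with given $(x,x')$ have total weight
at most $\mu_a(x)\mu_{a'}(x')$, and similarly for the other two pairs. Also,
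the triples with given $(x,\Lambda)$ have total weight at most
$\mu_a(x)f_b(\Lambda)$.

Discard the triples in which the joint probability of one of the three pairs
is less than half of the product of its two probabilities. Their weight is at
most $2(\tau_{aa'}+\tau_{ab}+\tau_{a'b})$. Discard also the triples with
\[
\mu_{ab}(\{x\}\times\Lambda)>\eps^{-8}\mu_a(x)f_b(\Lambda).
\]
Their weight is at most $\eps^8$, because the left hand sides, taken over all
$x$ and all lines through the point of $x$, sum to $1$. Do the same with
$a',x'$ in place of $a,x$.

Let $(x,x',y)$ be a remaining triple. The event $x_a=x$, $x_{a'}=x'$ has
probability at least $\frac12\mu_a(x)\mu_{a'}(x')$. On this event $V$
corresponds to $\Lambda$, and
\[
\nu_{a'}(y)=\frac{\mu_{ab}(x,y)}{\mu_{ab}(\{x\}\times\Lambda)}\geq
\frac{\eps^8\mu_b(y)}{2f_b(\Lambda)}.
\]
The same bound holds for $\nu_a(y)$. Thus the triple contributes at least
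$\frac14\eps^8\rho(x,x',y)$ to the conditional expectation of $\Theta$. Taking
expectations and using \eqref{e-tau} and~\eqref{e-upper}, we obtain
\[
\tfrac14\Ex\sum_\Lambda g(\Lambda)^2\leq6\eps^8+2\eps^8+4\eps^{-8}\Ex\Theta
\leq20\eps^8.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p-arc}]
Let $p$ be the point of $x_a$ and let $\Lambda$ be the line through $p$ and
the point of $x_c$. The mass after the projection is the probability of
$\Lambda\setminus\{p\}$ in the distribution of $x_c$ given $\Phi$ and $x_a$.
Given $\Phi$ and $a$, it exceeds $2\mu_c(\Lambda\setminus\{p\})$ with
probability at most $2\tau_{ac}$. By~\eqref{e-tau}, it is thus enough to
bound the probability of the following event when $x_a$ and $x_c$ are sampled
\emph{independently} from $\mu_a$ and $\mu_c$: both are light, their points
are distinct, and $\mu_c(\Lambda\setminus\{p\})>4\theta/\eps^2$. We divide
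this event into three cases.

\begin{enumerate}
\item Suppose that
$\lambda_c(\Lambda\setminus\{p\})\leq\eps\mu_c(\Lambda\setminus\{p\})$.
Summing over the lines through $p$, we see that this case has probability at
most $\eps$. In the other two cases we assume that this inequality fails, so
that $f_c(\Lambda)=\lambda_c(\Lambda)>4\theta/\eps$.

\item Suppose that $\lambda_a(\Lambda)<\eps f_c(\Lambda)$. This case has
probability at most $\sum_\Lambda\eps f_c(\Lambda)^2\leq2\eps$.

\item Otherwise $f_a(\Lambda)=\lambda_a(\Lambda)\geq\eps f_c(\Lambda)$. Let
$\varphi(\Lambda)$ be the fraction of the indices $i\in W\setminus R$ with
$f_i(\Lambda)\geq\eps f_c(\Lambda)$. By the Cauchy--Schwarz and H\"older
inequalities and~\eqref{e-norm}, the probability of this case given $\Phi$ is
at most
\[
\Ex_a\sum_{\Lambda:\,f_a\geq\eps f_c}f_af_c\ \leq\
\Bigl(2\sum_\Lambda\varphi f_c^2\Bigr)^{1/2}\ \leq\
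2\Bigl(\sum_\Lambda\varphi^3f_c^2\Bigr)^{1/6}.
\]
If $a,a',b$ were chosen from $W\setminus R$ independently, the average of
$\sum_\Lambda g^2$ would be at least $\eps^2\sum_\Lambda\varphi^3f_c^2$. Two
of the indices would coincide with probability at most $3/u\leq3\eps^{16}$.
So Lemma~\ref{l-exchange} and~\eqref{e-norm} give
$\Ex\sum_\Lambda\varphi^3f_c^2=O(\eps^6)$. By Jensen's inequality, this case
has probability $O(\eps)$.\qedhere
\end{enumerate}
\end{proof}

\section{The lower bound}\label{s-proof}

In this section $q$ is sufficiently large, and
\[
K=\bigl\lceil2^{\sqrt{\log\ell}}\bigr\rceil,\qquad
r_0=K^{60}\lceil\ell\rceil,\qquad u=r_0+K,\qquad L=4K^{70}\lceil\ell\rceil.
\]
Note that $2L\leq q$ and $\log L=O(\log^2K)$. If $h\geq100\log K$, then
$k=\lfloor Kh/100\rfloor$ satisfies $2^k\geq4L^2$. So Lemma~\ref{l-box} and
Proposition~\ref{p-poly} apply with this $k$.

\begin{proposition}\label{p-tree}
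Suppose that $N$ yields $h$, where $100\log K\leq h\leq\ell$. Put $k=\lfloor
Kh/100\rfloor$ and $m'=KN+r_0+L$. Then in every TTN matrix $T$ of order at
least $m'$ there is $m\leq m'$ such that the restriction of $X(m)$ to
$(m,m']$ has a $k$-tree.
\end{proposition}

\begin{proof}
Suppose not. Using Lemma~\ref{l-box}, fix for every $m\in[m'-L,m')$ a cover
of the restriction of $X(m)$ to $(m,m']$ by at most $2^{4k\ell}$ boxes of
side $2^{2k}$. We will construct a random arc whose points have small mass,
and project it to a line. The masses will stay small, while the boxes will
force them to be large. Put
\[
J_0=(KN,KN+r_0],\qquad W=(KN+r_0,m'],\qquad H=Kh/2\geq50k,\qquad G=2Kk.
\]

\emph{The arc.} Take the matrices $M=T_P[W|j_1,\dots,j_K]$ from
Lemma~\ref{l-stack}, each with one fixed choice of $P,j_1,\dots,j_K$. Their
columns are restrictions of elements of $X(m'-L)$. Hence there is a set of at
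least $2^{KhL-4Kk\ell}\geq2^{HL}$ of them in which each column stays in one
box. In this set every row $M_i$ takes at most $2^G$ values.

We shrink this set by a standard restriction argument (cf.~\cite{glmwz}). At
the beginning all rows are \emph{active}. Suppose that there are $t\geq1$
active rows and sets $A_i$ of size at most $2^{H/2}$ such that more than a
$2^{-tH/4}$ fraction of the current matrices have $M_i\in A_i$ in all these
rows. Then we keep only those matrices and make the $t$ rows inactive. When
the process stops, we have a set $\Omega$ of matrices and a set $W'$ of
active rows with
\[
2^{3HL/4}\leq|\Omega|\leq2^{HL/2+G|W'|}.
\]
Thus $|W'|\geq HL/(4G)\geq2L/K$. Choose $W_1,W_2\subseteq W'$ of size $L/K$
such that $W_1$ precedes $W_2$. Let $M$ be uniformly distributed in $\Omega$.
For any $t$ rows of $W'$ and any sets $A_i$ of size at most $2^{H/2}$,
\begin{equation}\label{e-spread}
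\Pr[M_i\in A_i\text{ in all these rows}]\leq2^{-tH/4}.
\end{equation}

For $i\in W$, let $x_i=(M_i,T[i|J_0])\in F^u$. By Fact~\ref{f}(c), these
vectors are the rows of $T_P[W|\{j_1,\dots,j_K\}\cup J_0]$. By
Fact~\ref{f}(a), they form a random arc. Each takes at most $2^G$ values.

We now choose indices, uniformly and independently of $M$. Choose
$w\in[2u,3u)$, a set $R_0\subseteq W_1$ of size $w$, a set $I_0\subseteq R_0$
of size $r_0$, and distinct $a_1,\dots,a_{K-2}\in W_1\setminus R_0$.
Independently, choose $w^*\in[0,u)$, a set $R^*\subseteq W_2$ of size $w^*$,
and $a_{K-1}\in W_2\setminus R^*$. For $0\leq s\leq K-2$ put
\[
I_s=I_0\cup\{a_1,\dots,a_s\},\qquad R_s=R_0\cup\{a_1,\dots,a_s\},\qquad
\theta_s=(8K^6)^s\,2^{2k-H/2}.
\]
Let $\mathcal E_s$ be the event that $\mass(a_j|I_s,R_s\cup R^*)\leq\theta_s$
for all $j$ with $s<j\leq K-1$.

\medskip
\emph{The masses are small at the beginning.} Fix $I_0$, $R_0$ and $R^*$. As
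$T[I_0|J_0]$ is nonsingular, we can identify $F^u/\langle x_{I_0}\rangle$
with $F^K$ by eliminating the last $r_0$ coordinates. The image of $x_i$ is
then $M_i$ minus a vector determined by $i$ and $x_{I_0}$. So, given
$x_{R_0\cup R^*}$, it lies in a box of side $2^{2k}$, and such a box contains
at most $2^{2k}$ vectors of any one-dimensional subspace. Fewer than
$1/\theta_0$ points have mass more than $\theta_0$. Hence these points come
from a set of at most $2^{H/2}$ values of $M_i$, which is determined by
$x_{R_0\cup R^*}$.

The variable $x_{R_0\cup R^*}$ takes at most $2^{4uG}$ values. Let $t=10uK$.
By~\eqref{e-spread} and the union bound, the probability that at least $t$
indices of $W'\setminus(R_0\cup R^*)$ have mass more than $\theta_0$ is at
most
\[
2^{4uG}L^t2^{-tH/4}\leq2^{4uG-tH/8}\leq2^{-uG}.
\]
Every $a_j$ is uniformly distributed on at least $L/K-3u$ indices, and
$t/(L/K-3u)=O(K^{-8})$. Therefore $\mathcal E_0$ fails with probability
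$O(1/K)$.

\medskip
\emph{The masses stay small.} Let $0\leq s\leq K-3$ and $j>s+1$. Condition on
$a_j$, $R^*$ and $x_{R^*}$. Apply Proposition~\ref{p-arc} with the index set
$W_1\setminus\{a_j\}$ and with
\[
c=a_j,\quad a=a_{s+1},\quad R=R_s,\quad I=I_s,\quad r=r_0+s,\quad
w_0=2u+s,\quad\theta=\theta_s,\quad\eps=K^{-3}.
\]
The indices have the required distribution. The numerical assumptions hold
because $G/r\leq K^{-58}$, $G\geq2K$ and $L/K\geq6u$. Summing over $j$, we see
that $\mathcal E_s$ holds and $\mathcal E_{s+1}$ fails with probability
$O(K^{-2})$. Hence $\mathcal E_{K-2}$ fails with probability $O(1/K)$.
Moreover,
\[
\log\theta_{K-2}\leq9K\log K+2k-Kh/4\leq-5k,
\]
since $9K\log K\leq0.09Kh$ and $7k\leq0.07Kh$. Writing $c=a_{K-1}$,
$I=I_{K-2}$ and $R=R_{K-2}\cup R^*$, we have shown that
\begin{equation}\label{e-small}
\Pr[\mass(c|I,R)\leq2^{-5k}]\geq1-O(1/K).
\end{equation}

\medskip
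\emph{The boxes make the last mass large.} Let $J=\{j_3,\dots,j_K\}\cup J_0$
and $m=\max W_1$. Then $(I,J)$ is a pattern of size $u-2$ that shares no row
and no column with $P$. The two vectors
\[
y=E_{P\cup(I,J)}t_{j_1},\qquad y'=E_{P\cup(I,J)}t_{j_2}
\]
belong to $X(m)$. By Fact~\ref{f}(a), $(y_c,y'_c)$ is the image of $x_c$
under a linear map $F^u\to F^2$ that is determined by $x_I$ and has kernel
$\langle x_I\rangle$. Let $\beta$ be the pair consisting of the first boxes
of our cover that contain the restrictions of $y$ and $y'$. It depends only
on $M$ and $I$, and takes at most $2^{8k\ell}$ values. Since $c>m$, the point
of $x_c$ always lies on a list of at most $2^{4k}$ points determined by $c$,
$x_I$ and~$\beta$.

If $x_c$ were resampled given $x_R$, independently of $\beta$, then its point
would be on the list and have mass at most $2^{-5k}$ with probability at most
$2^{-k}$. The relative entropy of the true distribution with respect to this
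one is the average mutual information of $x_c$ and $\beta$ given $x_R$. By
the chain rule along a random ordering of $W_2$, and because $w^*$ takes $u$
values, it is at most $8k\ell/u\leq k/10$. The data processing inequality now
gives
\[
k\cdot\Pr[\mass(c|I,R)\leq2^{-5k}]-1\leq k/10,
\]
which contradicts~\eqref{e-small}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $N$ yields $h$, where $N\geq hL$ and $100\log K\leq h\leq\ell$.
With $k$ and $m'$ as above we have $m'+kL\leq2KN$ and $k/20\geq Kh/4000$. So
Propositions \ref{p-tree} and~\ref{p-poly} show that $2KN$ yields $Kh/4000$.

By Lemma~\ref{l-base}, we can start with $h_0=\lceil100\log K\rceil$ and
$N_0=16^{h_0}L\leq16K^{400}L$. Put $N_j=(2K)^jN_0$ and $h_j=(K/4000)^jh_0$, so
that $N_j\geq h_jL$. Let $j$ be the first index with $h_j\geq\ell$. By
induction $N_j$ yields $h_j$, hence $n<N_j+L$. We have $(K/4000)^j\leq K\ell$
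and $j=O(\sqrt{\log\ell})$. Therefore
\[
n<8000^jK\ell N_0+L\leq\ell^2\,2^{O(\sqrt{\log\ell})}.
\]
We may assume that $\ell\leq n$, and then this is the required bound for
large $q$.

Finally, the ratios of the first two columns in the rows $2,\dots,n$ are
distinct and nonzero, so $n\leq q$. Thus the finitely many remaining fields
are covered by increasing $C$.
\end{proof}

\section{MDS tree codes and Birkhoff interpolation}

Pudl\'ak~\cite{pudlak} proved that an MDS linear tree code $F^n\to F^{2n}$
exists if and only if there is a TTN matrix of order $n$ over $F$. (A
parity-check matrix of the code is obtained by interleaving the columns of
this matrix with those of the identity matrix.) Hence we have:

\begin{corollary}
If there is an MDS linear tree code $F^n\to F^{2n}$, then
$|F|\geq2^{n^{1/2-o(1)}}$.
\end{corollary}

In two-point Birkhoff interpolation we prescribe the values of $n$ selected
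derivatives of a polynomial of degree less than $n$ at two points. P\'olya's
theorem says that in characteristic zero the problem is always solvable,
provided that for every $s\leq n$ at least $s$ of the prescribed derivatives
have order less than $s$. For a prime $p\geq n$, this statement holds over
$\mathbb F_p$ if and only if the Pascal matrix
$\bigl(\binom ij\bigr)_{0\leq i,j<n}$ is TTN modulo $p$~\cite{pudlak}.
Theorem~\ref{main} applies to the reduction of any integer matrix.

\begin{corollary}
Let $p$ be a prime with $\log p<\sqrt n\cdot2^{-C\sqrt{\log n}}$. Every lower
triangular integer matrix $T$ of order $n$ has a pattern $(I,J)$ such that
$p$ divides $\det T[I|J]$. In particular, if also $p\geq n$, then P\'olya's
theorem for polynomials of degree less than $n$ fails over $\mathbb F_p$.
\end{corollary}

The exponent $1/2$ is the limit of our way of counting. The proof ends by
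producing more than $2^{\ell^2}$ distinct elements of $X(n)$, whereas $X(n)$
never has more than $n4^n$ elements. So a different argument is needed to
close the gap between our bound and the upper bound~$4^n$.

\begin{problem}
Do triangular totally nonsingular matrices of order $n$ require fields with
$2^{\Omega(n)}$ elements?
\end{problem}

\begin{thebibliography}{99}

\bibitem{ardila}
F. Ardila: The Catalan matroid. J. Combin. Theory Ser. A 104 (2003), 49--62.

\bibitem{carbery-iliopoulou}
A. Carbery and M. Iliopoulou: Counting joints in vector spaces over arbitrary
fields. arXiv:1403.6438 (2014).

\bibitem{chen}
Z. Chen: A lower bound on the field size of convolutional codes with a
maximum distance profile and an improved construction. arXiv:2305.08388
(2023).

\bibitem{cover-thomas}
T. M. Cover and J. A. Thomas: \emph{Elements of Information Theory.} 2nd ed.,
Wiley, 2006.

\bibitem{dittmer-ostrovsky}
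S. Dittmer and R. Ostrovsky: Explicit $O(1)$ tree code. arXiv:2611.35200
(2026).

\bibitem{glmwz}
M. G\"o\"os, S. Lovett, R. Meka, T. Watson and D. Zuckerman: Rectangles are
nonnegative juntas. SIAM J. Comput. 45 (2016), 1835--1869.

\bibitem{guth-katz}
L. Guth and N. H. Katz: Algebraic methods in discrete analogs of the Kakeya
problem. Adv. Math. 225 (2010), 2828--2839.

\bibitem{hst}
R. Hutchinson, R. Smarandache and J. Trumpf: On superregular matrices and MDP
convolutional codes. Linear Algebra Appl. 428 (2008), 2585--2596.

\bibitem{kss}
H. Kaplan, M. Sharir and E. Shustin: On lines and joints. Discrete Comput.
Geom. 44 (2010), 838--843.

\bibitem{littlestone}
N. Littlestone: Learning quickly when irrelevant attributes abound: a new
linear-threshold algorithm. Machine Learning 2 (1988), 285--318.

\bibitem{pudlak}
P. Pudl\'ak: Linear tree codes and the problem of explicit constructions.
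Linear Algebra Appl. 490 (2016), 124--144; arXiv:1310.5684.

\bibitem{pudlak22}
P. Pudl\'ak: On matrices potentially useful for tree codes. Inform. Process.
Lett. 174 (2022), 106180.

\bibitem{quilodran}
R. Quilodr\'an: The joints problem in $\mathbb R^n$. SIAM J. Discrete Math.
23 (2010), 2211--2213.

\bibitem{raghavendra-tan}
P. Raghavendra and N. Tan: Approximating CSPs with global cardinality
constraints using SDP hierarchies. Proc. SODA 2012, 373--387.

\bibitem{schulman}
L. J. Schulman: Coding for interactive communication. IEEE Trans. Inform.
Theory 42 (1996), 1745--1756.

\bibitem{sqf}
H. Shi, R. Qiu and W. Fang: Field sizes of maximum distance profile
convolutional codes: constructions and lower bounds. arXiv:2612.26570 (2026).

\bibitem{wang}
H. Wang: Explicit asymptotically good linear tree codes with efficient
decoding. arXiv:2612.00857 (2026).

\end{thebibliography}

\end{document}
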